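\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Wo}{W_{\infty}\omega}
\newcommand{\WO}{W_{\infty}\Omega}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\dlog}{dlog}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{step}{Step}
\newtheorem{theoremA}{Theorem}
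\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{Quasi-$F$-regularity of klt singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a Gorenstein singularity over a perfect field is quasi-$F$-regular if and only if it is klt and quasi-$F$-split, and we give the corresponding equivalence for $\Q$-Gorenstein singularities. Resolution of singularities is not assumed.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Strong $F$-regularity is the Frobenius-theoretic counterpart of being Kawamata log terminal. In a fixed characteristic it is the stronger condition, and it already fails for some rational double points. Yobuko's quasi-$F$-splitting \cite{Yob19} replaces the Frobenius of a ring by that of its ring of Witt vectors, and Tanaka, Witaszek, and Yobuko \cite{TWY} built on it to define quasi-$F$-regularity.

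Kawakami, Takamatsu, Tanaka, Witaszek, Yobuko, and Yoshikawa proved that a quasi-$F$-regular $\Q$-Gorenstein ring is klt \cite[Theorem A]{KTTWYY}. A klt singularity need not be quasi-$F$-regular. In this article we determine exactly what has to be added, and so strengthen their theorem to an equivalence, in every dimension and every positive characteristic.

\begin{theoremA}[Corollary \ref{c-gor}]\label{i-gor}
Let $R$ be a normal Gorenstein domain essentially of finite type over a perfect field of characteristic $p>0$. Then $R$ is quasi-$F$-regular if and only if it is klt and quasi-$F$-split.
\end{theoremA}

In particular, Gorenstein $F$-pure klt singularities are quasi-$F$-regular. The theorem has no classical analogue: the rational double point $z^2+xyz+x^2y+xy^2=0$ in characteristic two is $F$-pure and klt, but not strongly $F$-regular.

For $\Q$-Gorenstein rings there is one further obstruction (Example \ref{e-totaro}). Both obstructions can be read off from the module
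\[
H^r_\m(WR(L)):=\varprojlim_n H^r_\m(W_nR(L)),\qquad L=K_R+\Delta .
\]

\begin{theoremA}[Theorem \ref{t-main}]\label{i-main}
Let $(R,\m)$ be an $r$-dimensional normal local domain essentially of finite type over a perfect field of characteristic $p>0$. Let $\Delta$ be a $\Q$-divisor with standard coefficients such that $L=K_R+\Delta$ is $\Q$-Cartier. The following are equivalent.
\begin{enumerate}
\item $(R,\Delta)$ is quasi-$F$-regular.
\item $(R,\Delta)$ is klt and $H^r_\m(WR(L))$ has no $p$-torsion.
\item $(R,\Delta)$ is klt and quasi-$F$-split, and
\[
V\colon H^r_\m(W_nR(p^{e+1}L))\to H^r_\m(W_{n+1}R(p^eL))
\]
is injective for all $n\geq1$ and $e\geq0$.
\end{enumerate}
\end{theoremA}

The injectivity in (3) is automatic if the modules $R(p^eL)$ are Cohen-Macaulay.

We work with the dual object $\Wo_R=\varinjlim_nW_n\omega_R$, whose elements are de Rham-Witt forms of top degree on the regular locus of $R$. The main ingredient is the following theorem, in which $K_R$ need not be $\Q$-Cartier.

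\begin{theoremA}[Theorems \ref{t-extension} and \ref{t-tau}]\label{i-ext}
Let $R$ be a normal domain of klt type, essentially of finite type over a perfect field of characteristic $p>0$.
\begin{enumerate}
\item The forms in a $p$-divisible subgroup of $\Wo_R$ are regular along every prime divisor over $\Spec R$.
\item If $\Wo_R$ is $p$-divisible, then the quasi-test submodule $\tau^q(\omega_R)$ equals $\omega_R$.
\end{enumerate}
\end{theoremA}

\begin{proof}[Sketch of the proof]
For (1), an alteration shows that the divisors along which there is a pole form finitely many monomial cones. We choose a suitable edge $v$ of one of them, and degenerate $R$, together with a Cartier map, to a graded ring attached to $v$. This ring need not be finitely generated. In place of its prime divisors we use the extremal rays of a cone of functionals, which exist by the Krein-Milman theorem. The klt condition turns the residue of a form along $v$ into an element of negative degree. This element must be negative on some extremal ray, and we show that no such ray exists.

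If (2) fails, then $H^r_\m(WR)$ contains a nonzero $F$-crystal which is killed by a test element, after a localisation and an extension of the ground field. By (1), this crystal survives on every regular alteration. A computation with the de Rham-Witt complex shows that it becomes torsion on some regular alteration.
\end{proof}

\subsection{Earlier work}
The converse of \cite[Theorem A]{KTTWYY} was known in dimension two, and for $\Q$-factorial threefolds when $p>42$ \cite[Theorems C and B]{KTTWYY}. The closest result in arbitrary dimension is \cite[Theorem G]{KTTWYY}, which deduces global quasi-$F$-regularity from quasi-$F$-splitting for $\Q$-factorial Fano varieties with strongly $F$-regular singularities. The relation with log canonical singularities is studied in \cite{STY}. In \cite[Theorem B]{KTY}, Cohen-Macaulay quasi-$F$-injective rings are characterised by the injectivity of Frobenius on $H^r_\m(WR)$.

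Baudin, Kawakami, and R\"osler \cite{BKR} state an extension theorem for all Witt forms of top degree on varieties of klt type which admit a resolution. Theorem \ref{i-ext}(1) concerns only divisible forms but needs no resolution, and we do not use their result. Proposition \ref{p-kill} is in the spirit of Baudin's Grauert-Riemenschneider theorem for Witt canonical sheaves \cite{Bau}. Its proof combines the slope argument of Bloch and Illusie \cite{Ill79} with the form of Serre vanishing used by Tanaka \cite{Tan22}. Lemma \ref{l-ray} is an instance of Choquet's theory of caps \cite{Phe}.

\subsection{Remark}
Neither of the two conditions in Theorem \ref{i-gor} implies the other. The cone over an ordinary elliptic curve is $F$-split and not klt, and in every characteristic there are Gorenstein canonical fourfolds which are not quasi-$F$-split \cite{TY}. The condition on $V$ in Theorem \ref{i-main}(3) cannot be dropped either.

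\begin{example}\label{e-totaro}
Let $p=2$ and let $X$ be the quotient of $\mathbb G_m^3$ by the inversion. Then $X$ is terminal and not Cohen-Macaulay \cite[Theorem 5.1]{Tot19}. The toric volume form and the toric Frobenius splitting are invariant, so $K_X\sim0$ and $X$ is $F$-split. By \cite[Theorem D]{KTTWYY}, $X$ is not quasi-$F$-regular.
\end{example}

Our proofs use alterations and the uniformisation of Abhyankar valuations, which is why the rings are essentially of finite type over a field. We do not prove the equivalence for arbitrary $F$-finite rings or for arbitrary coefficients of $\Delta$.

\section{Preliminaries}

\subsection{Notation}
\begin{enumerate}
\item $k$ is a perfect field of characteristic $p>0$. A \emph{$k$-domain} is an integral domain essentially of finite type over $k$. Unless stated otherwise, $K$ is its fraction field and $d$ is the transcendence degree of $K/k$.
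\item Valuations are trivial on $k$. We write $\cO_v$, $\m_v$, $\kappa(v)$ for the valuation ring, its maximal ideal, and its residue field. A valuation is \emph{over $R$} if $R\subseteq\cO_v$. It is \emph{divisorial} if it is a multiple of the order along a prime divisor on a normal model. It is \emph{Abhyankar} if its rational rank and the transcendence degree of $\kappa(v)/k$ add up to $d$.
\item A pair $(R,\Delta)$ is \emph{klt} if $R$ is normal, $\Delta\geq0$, $K_R+\Delta$ is $\Q$-Cartier, and every divisorial valuation over $R$ has positive log discrepancy. If such a $\Delta$ exists, then $R$ is \emph{of klt type}. The \emph{standard coefficients} are the numbers $1-1/m$ with $m\in\Z_{>0}$.
\item A $p$-primary abelian group $N$ is \emph{divisible} if $pN=N$. Then $mN=N$ for every integer $m\neq0$.
\item For $x=(x_1,\dots,x_d)$ we set $dx=dx_1\wedge\dots\wedge dx_d$, and we define $\dlog x$ and $\dlog[x]$ in the same way. Square brackets denote Teichm\"uller lifts.
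\item Let $q=p^e$ and let $C$ be the Cartier operator on $\omega_K=\Omega^d_K$. An element $\vartheta=u\eta^{1-q}\in\omega_K^{\otimes(1-q)}$, with $u\in K$ and $0\neq\eta\in\omega_K$, has the \emph{associated Cartier map}
\[
\psi\colon K\to K,\qquad \psi(f)=C^e(uf\eta)/\eta .
\]
This map depends only on $\vartheta$.
\end{enumerate}

\subsection{Witt dualising modules of infinite length}
By Ekedahl's duality \cite{Eke84}, the dualising module $W_n\omega_R$ of a normal $k$-domain $R$ consists of the elements of $W_n\omega_K:=W_n\Omega^d_K$ which are regular at the primes of height one. The restriction map and the Verschiebung of Witt vectors are dual to the operators $\underline p$ and $F$ of the de Rham-Witt complex. The Frobenius endomorphism of $W_nR$ is dual to the map $T$ with $\underline p\,T=V$. See \cite[Section 9]{KTTWYY}.

The maps $\underline p\colon W_n\omega_K\to W_{n+1}\omega_K$ are injective, and we treat them as inclusions. Set $\Wo_K=\bigcup_nW_n\omega_K$. The operators $V$ and $F$ induce endomorphisms $T$ and $\Phi$ of $\Wo_K$, and
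\begin{equation}\label{e-basic}
\begin{gathered}
T\Phi=\Phi T=p,\qquad \Ker\Phi^n=W_n\omega_K,\\
T([a]^p\xi)=[a]T\xi,\qquad \Phi([a]\xi)=[a]^p\Phi\xi .
\end{gathered}
\end{equation}
The map $T$ preserves $W_n\omega_K$, fixes the forms $\dlog[x]\in W_n\omega_K$, and equals $C$ on $\omega_K$.

For a $\Q$-divisor $D$ on $\Spec R$, we regard $W_n\omega_R(-D)=\Hom(W_nR(D),W_n\omega_R)$ as a submodule of $W_n\omega_K$, and we let $\Wo_R(-D)$ be the union of these modules. We have
\[
T\colon\Wo_R(-pD)\to\Wo_R(-D),\qquad \Phi\colon\Wo_R(-D)\to\Wo_R(-pD).
\]
The kernel of the second map is $\omega_R(-D)=\{\eta\in\omega_K\mid \dv(\eta)\geq\lfloor D\rfloor\}$.

Suppose that $(R,\m)$ is local of dimension $r$, and let $E_n$ be the injective hull of the residue field over $W_nR$. Then $\Hom(-,\bigcup_nE_n)$ is exact and faithful on those $WR$-modules which are unions of $W_nR$-modules. By local duality it takes $\Wo_R(-D)$ to $H^r_\m(WR(D))$, and it takes $T$ and $\Phi$ to $F$ and $V$. In particular,
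\begin{equation}\label{e-dual}
\Wo_R(-D)\text{ is divisible}\iff H^r_\m(WR(D))\text{ has no $p$-torsion}.
\end{equation}

For any $k$-algebra $B$ with fraction field $K$, let $\WO_B\subseteq\Wo_K$ be the union of the images of the modules $W_n\Omega^d_B$. It is a $WB$-submodule which is stable under $T$ and $\Phi$. It equals $\Wo_B$ if $B$ is a regular $k$-domain.

For a finite extension $K\subseteq K'$, the pullback $f^*\colon\Wo_K\to\Wo_{K'}$ commutes with $T$ and $\Phi$. The trace map $\Tr\colon\Wo_{K'}\to\Wo_K$ of duality theory satisfies
\begin{equation}\label{e-trace}
\Tr\circ f^*=[K':K]
\end{equation}
(see \cite[Chapter II]{Gro85} and \cite[Section 2]{CR12}). If $R'$ is the normalisation of $R$ in $K'$, then $\Tr(\Wo_{R'})\subseteq\Wo_R$.

\subsection{Quasi-test submodules}
Let $R$ be a normal $k$-domain. By \cite[Proposition 3.6]{KTTWYY}, there is a smallest $T$-stable submodule $\tau(W_n\omega_R)\subseteq W_n\omega_R$ which agrees with $W_n\omega_R$ on a dense open set. We also use the version $\tau(W_n\omega_R,D)\subseteq W_n\omega_R(-D)$ from \cite[Section 4.1]{KTTWYY}. These modules increase with $n$, and we set
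\[
\tau_R=\bigcup_n\tau(W_n\omega_R),\qquad \tau_R(D)=\bigcup_n\tau(W_n\omega_R,D).
\]
They commute with localisation, and $\tau^q(\omega_R)=\tau_R\cap\omega_R$ by definition.

\begin{lemma}\label{l-tau}
Let $R$ be a normal $k$-domain. In {\rm(3)} and {\rm(4)}, assume that $R$ is local and that $D$ is $\Q$-Cartier.
\begin{enumerate}
\item There is $0\neq c\in R$ with $[c]\Wo_R\subseteq\tau_R\subseteq\WO_R$.
\item $\tau_R=p\tau_R=\Phi\tau_R$.
\item $T\tau_R(pD)\subseteq\tau_R(D)$.
\item Let $R'$ be the normalisation of $R$ in a finite extension in which $D$ pulls back to a principal divisor $\dv(z)$. Then $\tau_R(D)=\Tr([z]\tau_{R'})$. In particular, $\tau_R(D)$ is divisible.
\end{enumerate}
\end{lemma}

\begin{proof}
The first inclusion in (1) holds for the square of a test element \cite[Proposition 3.5(2)]{KTTWYY}. The modules $\WO_R\cap W_n\omega_R$ and $p\,\tau(W_{n+1}\omega_R)$ are $T$-stable and agree with $W_n\omega_R$ on a dense open set, so they contain $\tau(W_n\omega_R)$. This proves the second inclusion and $\tau_R=p\tau_R$.

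We have $\tau_R=\sum_eT^e([c]\Wo_R)$ by \cite[Proposition 3.6(2)]{KTTWYY}. Hence $\Phi\tau_R\subseteq\tau_R=\Phi T\tau_R\subseteq\Phi\tau_R$, which gives (2). Assertion (3) follows from the formula $\tau_R(D)=\sum_eT^e([c']\Wo_R(-p^eD))$, valid for sufficiently divisible $c'$ \cite[Proposition 4.25]{KTTWYY}. Assertion (4) follows from \cite[Propositions 5.3 and 5.6]{KTTWYY} and (2).
\end{proof}

Fix $0\neq\theta\in\omega_K$ and set $L=\dv(\theta)+\Delta$, where $\lfloor\Delta\rfloor=0$ and $L$ is $\Q$-Cartier. Then $\omega_R(-L)=R\theta$, and
\begin{equation}\label{e-criteria}
\begin{aligned}
(R,\Delta)\text{ is quasi-$F$-split}&\iff\theta\in T(\Wo_R(-pL)),\\
(R,\Delta)\text{ is quasi-$F$-regular}&\iff\theta\in\tau_R(L).
\end{aligned}
\end{equation}
The first line is the dual of the defining pushout diagram. The second is \cite[Proposition 4.30]{KTTWYY}.

\subsection{Valuations}

\begin{lemma}\label{l-valring}
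For every valuation ring $\cO$ of $K/k$, the map $\Omega^d_\cO\to\omega_K$ is injective and $\WO_\cO\cap\omega_K=\Omega^d_\cO$.
\end{lemma}

\begin{proof}
By results of Gabber and Ramero, $\Omega^1_\cO$ is flat and the Cartier isomorphism holds for $\cO$ (see \cite[Section 2]{KM21}). Thus $\Omega^d_\cO\subseteq\omega_K$ and $\Omega^{d+1}_\cO=0$, and $F^n\colon W_{n+1}\Omega^d_\cO\to\Omega^d_\cO$ is surjective \cite[proof of Corollary 2.7]{KM21}. Moreover, $W\Omega_\cO$ has no $p$-torsion, and a form lies in the image of $F$ if its differential is divisible by $p$ \cite[Theorem 2.8]{KM21}.

Suppose that $x\in W\Omega^d_\cO$ and $Fx=V^na+dV^nb$. Then $da=F^ndFx$ is divisible by $p$, so $a=Fa'$ and $x=V^na'+dV^{n+1}b$. Therefore
\[
\Ker(F\colon W_{n+1}\Omega^d_\cO\to W_n\Omega^d_\cO)=V^n\Omega^d_\cO=p^nW_{n+1}\Omega^d_\cO .
\]
Multiplication by $p^n$ factors through the restriction to $\Omega^d_\cO$. So this kernel maps isomorphically onto $\Omega^d_\cO\subseteq\Wo_K$. By induction on $n$, each map $W_n\Omega^d_\cO\to\Wo_K$ is injective. The lemma now follows from $\omega_K=\Ker\Phi$.
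\end{proof}

\begin{lemma}\label{l-chart}
Let $w$ be an Abhyankar valuation, of any rank, over a $k$-domain $R$. Take $0\neq\theta\in\omega_K$ and a finite set $S\subseteq\cO_w\setminus\{0\}$. There is a regular affine scheme $U$, birational and of finite type over $R$, with the following properties.
\begin{enumerate}
\item $w$ has a centre on $U$, with regular parameters $x_1,\dots,x_r$ whose values form a basis of the value group.
\item $S\subseteq\cO(U)$, and $\dv(x_1\cdots x_r)$ is a simple normal crossing divisor which supports $\dv(\theta)$ and $\dv(s)$ for all $s\in S$.
\end{enumerate}
\end{lemma}

\begin{proof}
The value group and the residue field of $w$ are finitely generated. Choose $z_1,\dots,z_r$ whose values form a basis of the value group, and units $z_{r+1},\dots,z_d$ whose residues form a separating transcendence basis of $\kappa(w)/k$.

By \cite[Theorem 1.1]{KK05}, $w$ is centred at a smooth point of codimension $r$ on some model, at which finitely many prescribed elements of $\cO_w$ are units times monomials in regular parameters $x_1,\dots,x_r$. We prescribe $S$, generators of an algebra of which $R$ is a localisation, and the elements $z_i$ and $\theta/\dlog z$ or their inverses.

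The exponent matrix of $z_1,\dots,z_r$ is then unimodular. Hence the residue of $\dlog z$ at the centre is $\pm\dlog(\bar z_{r+1},\dots,\bar z_d)\neq0$, so $\dlog z$ generates the module of logarithmic forms there. A small neighbourhood of the centre has the required properties.
\end{proof}

\subsection{Logarithmic poles}
We call a divisorial valuation $v$ a \emph{pole} of a subgroup $N\subseteq\Wo_K$ if $N\not\subseteq\Wo_{\cO_v}$.

Let $B$ be a regular local $k$-domain, let $x_1,\dots,x_r$ be part of a regular system of parameters, and set $D=\dv(x_1\cdots x_r)$. Choose units $x_{r+1},\dots,x_d$ such that the $dx_i$ form a basis of $\Omega^1_B$. Set
\[
\Wo_B(\log D)=\bigcap_{\epsilon>0}\Wo_B(\epsilon D).
\]
This group is generated by the forms
\begin{equation}\label{e-gen}
T^{n-1}([a]\dlog[x])\in W_n\omega_K\qquad(a\in B,\ n\geq1).
\end{equation}
Indeed, these forms belong to it, because $[a]\dlog[x]=T^e([a]^{p^e}\dlog[x])$ lies in $\Wo_B(p^{-e}D)$ for every $e$. The map $\Phi^{n-1}$ sends \eqref{e-gen} to $a\dlog x$, which is an arbitrary element of $\omega_B(D)$. So they generate, by induction on $n$.

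Thus we are dealing with the usual logarithmic de Rham-Witt forms, and we have their residue map (see \cite{Mok93})
\[
\Res_D\colon\Wo_B(\log D)\to\Wo_{B/(x_1,\dots,x_r)}.
\]
It commutes with $T$ and $\Phi$ and sends $[a]\dlog[x]$ to $\pm[\bar a]\dlog[\bar x_{r+1},\dots,\bar x_d]$. It can be computed along one component of $D$ at a time. If $B=\cO_v$ and $r=1$, we write $\Res_v$. Its kernel is $\Wo_{\cO_v}$.

\begin{lemma}\label{l-snc}
Let $N\subseteq\Wo_K$ be a subgroup with $TN=N$ and $N\subseteq\Wo_B(mD)$ for some $m$.
\begin{enumerate}
\item $N\subseteq\Wo_B(\log D)$.
\item Let $v$ be a pole of $N$ centred at the closed point of $B$. Then $r=\dim B$ and $\Res_DN\neq0$. Moreover, $v$ is monomial in $x_1,\dots,x_r$, and its restriction to $k(x_1,\dots,x_d)$ is monomial.
\item If $r=\dim B$ and $\Res_DN\neq0$, then every nontrivial valuation which is monomial in $x_1,\dots,x_r$ with weights in $\Q_{\geq0}$ is a pole of $N$.
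\end{enumerate}
\end{lemma}

\begin{proof}
We have $N=T^eN\subseteq\Wo_B(p^{-e}mD)$ for all $e$, which gives (1).

Let $v$ be a divisorial valuation with value group $\Z$, centred at the closed point. After a unimodular monomial change of $x$, we get $x'$ with $v(x'_i)=0$ for $i<d$. Then
\begin{equation}\label{e-res}
\Res_v([a]\dlog[x])=\pm v(x'_d)\,[\bar a]\dlog[\bar x'_1,\dots,\bar x'_{d-1}].
\end{equation}
This vanishes if $\bar x'_1,\dots,\bar x'_{d-1}$ are algebraically dependent over $k$. So if $v$ is a pole, then it is monomial on $k(x_1,\dots,x_d)$. In that case $\bar x_{r+1},\dots,\bar x_d$ are algebraically independent in the residue field of $B$, so $r=\dim B$. The initial forms of $x_1,\dots,x_r$ are algebraically independent over this residue field, so $v$ is monomial on $B$.

For such a monomial $v$ we have $v(x'_d)=\pm1$, and $\kappa(v)$ is obtained from the residue field of $B$ by adjoining $r-1$ variables $y$. By \eqref{e-res}, $\Res_v\xi=\pm\Res_D\xi\wedge\dlog[y]$ for $\xi\in N$. Hence $v$ is a pole if and only if $\Res_DN\neq0$. This proves (2), and it proves (3) for positive weights.

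If some weights vanish, we apply this to the sum $D'$ of the components with positive weight, at the generic point of their intersection. The map $\Res_D$ factors through $\Res_{D'}$, so $\Res_{D'}N\neq0$.
\end{proof}

\section{Extremal valuations of graded rings}\label{s-extremal}

In a Noetherian normal domain, a rational function which is not regular has a pole along a prime divisor. This section provides a substitute for graded rings which carry a Cartier map but may fail to be Noetherian.

\begin{notation}\label{n-graded}
Let $\kappa$ be a countable field, finitely generated of transcendence degree $d-1$ over $k$. Let $\Lambda$ be the multiplicative group of nonzero homogeneous elements of $\kappa[t,t^{-1}]$, where $\deg t=1$. Let $G\subseteq\kappa[t]$ be a graded $k$-subalgebra such that $G\cap\Lambda$ generates the group $\Lambda$.

Let $P\subseteq\Lambda$ be the monoid of elements which are integral over $G$. Let $P^*$ be the convex cone of homomorphisms $\Lambda\to\R$ which are nonnegative on $P$. Note that $\deg\in P^*$.
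\end{notation}

\begin{lemma}\label{l-ray}
Take $h\in\Lambda$ with $\deg h<0$. There is $\ell\in P^*$ which spans an extremal ray and satisfies $\ell(h)<0$.
\end{lemma}

\begin{proof}
Enumerate $P=\{g_1,g_2,\dots\}$. Choose $\epsilon_j>0$ such that $s(\ell):=\sum_j\epsilon_j\ell(g_j)$ satisfies $s(\deg)\leq1$. The set $\{\ell\in P^*\mid s(\ell)\leq1\}$ is convex, and it is compact for pointwise convergence. By the Krein-Milman theorem it has an extreme point $\ell$ with $\ell(h)<0$. Then $s(\ell)=1$.

If $\ell=\ell'+\ell''$ with nonzero $\ell',\ell''\in P^*$, then $\ell$ is a convex combination of $\ell'/s(\ell')$ and $\ell''/s(\ell'')$. Hence $\ell'$ and $\ell''$ are proportional to $\ell$.
\end{proof}

\begin{lemma}\label{l-peak}
Suppose that $\ell$ spans an extremal ray of $P^*$.
\begin{enumerate}
\item Take $\epsilon>0$ and $a_1,\dots,a_n\in\Lambda$ with $\ell(a_i)\geq0$. There are $m\geq1$ and $f\in P$ such that $\ell(f)<\epsilon m$ and $fa_i^m\in P$ for all $i$.
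\item The restriction of $\ell$ to $\kappa^\times$ is a real valuation, possibly trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P_\Q\subseteq\Lambda\otimes\Q$ be the cone spanned by $P$. We keep the multiplicative notation. The function
\[
\mu(a)=\inf\{\ell(f)\mid f\in P_\Q,\ fa\in P_\Q\}
\]
is finite, nonnegative, and sublinear on $\Lambda\otimes\Q$. Fix $a$ with $\ell(a)\geq0$. By the Hahn-Banach theorem there is a linear function $\lambda\leq\mu$ with $\lambda(a)=\mu(a)$.

For $g\in P$ we have $\mu(g)=0$ and $\mu(g^{-1})\leq\ell(g)$. Hence $0\leq-\lambda\leq\ell$ on $P$. By extremality, $-\lambda$ is a nonnegative multiple of $\ell$, and so $\mu(a)=0$. We apply this to each $a_i$, multiply the resulting elements $f$, and clear denominators. This proves (1).

For (2), take $a\in\kappa\setminus\{0,-1\}$ with $\ell(a)\geq0$, and choose $f$ and $m$ for $a$ as in (1). For $0\leq j\leq m$ we have $(fa^j)^m=f^{m-j}(fa^m)^j$, so $fa^j\in P$. Thus $f(1+a)^m\in P$, and $\ell(1+a)>-\epsilon$. Since $\epsilon$ is arbitrary, $\ell(1+a)\geq0$.
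\end{proof}

\begin{proposition}\label{p-extremal}
Let $\bar\vartheta\in\omega_{\kappa(t)}^{\otimes(1-q)}$ be nonzero and homogeneous, and assume that its Cartier map $\bar\psi$ preserves $G$. For $0\neq\omega\in\omega_\kappa$ set
\[
h_\omega=\bar\vartheta\cdot(\omega\wedge\dlog t)^{q-1}\in\Lambda .
\]
Suppose that $\ell$ spans an extremal ray of $P^*$ and that the valuation $w=\ell|_{\kappa^\times}$ is nontrivial. Then $\ell(h_\omega)\geq0$ for all $0\neq\omega\in\Omega^{d-1}_{\cO_w}$.
\end{proposition}

\begin{proof}
Take $y_1,\dots,y_d\in\Lambda$ with $\ell(y_i)\geq0$ and $dy\neq0$, and set $u=\bar\vartheta\cdot(dy)^{q-1}$. We first show that $\ell(u)\geq0$.

Apply Lemma \ref{l-peak}(1) to the monomials $y^I$ with $I\in\{0,1\}^d$. We get $f$ and $m$ with $\ell(f)<\epsilon m$ and $fy^I\in P$ for all integral $I\in[0,m]^d$. These finitely many elements generate a finite $G$-algebra, so there is $b\in\Lambda$ such that
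\[
bf^jy^I\in G\qquad\text{for all $j\geq0$ and all integral $I\in[0,mj]^d$}.
\]
Take $Q=q^n$ and $j=\lceil Q/m\rceil$. Since $y$ is a $p$-basis of $\kappa(t)$, we have
\[
u^{\frac{Q-1}{q-1}}\,bf^j=\sum_{I\in[0,Q-1]^d}z_I^Qy^I,\qquad z_I=\bar\psi^n\bigl(bf^j(y_1\cdots y_d)^{Q-1}y^{-I}\bigr)\in G .
\]
The nonzero terms of this sum are homogeneous of the same degree, and $\ell$ is nonnegative on each of them. By Lemma \ref{l-peak}(2), $\ell$ is nonnegative on the sum. Dividing by $Q$ and letting $n\to\infty$, we get $\ell(u)/(q-1)+\epsilon\geq0$. Hence $\ell(u)\geq0$.

Every element of $\Omega^{d-1}_{\cO_w}$ is an $\cO_w$-multiple of a form $dy_1\wedge\dots\wedge dy_{d-1}$ with $y_i\in\cO_w$. So we may assume that $\omega$ is such a form. As $w$ is nontrivial, its centre on $k[y_1,\dots,y_{d-1}]$ is a nonzero prime ideal. A nonzero polynomial of least degree in this ideal is not a $p$-th power, so one of its partial derivatives is a unit of $\cO_w$. Replacing the corresponding variable by this polynomial, we may assume that $w(y_1)>0$.

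Choose $i\in\Z$ such that $t'=ty_1^i$ satisfies $0\leq\ell(t')<\ell(y_1)$. Then
\[
\omega\wedge\dlog t=d(y_1/t')\wedge dy_2\wedge\dots\wedge dy_{d-1}\wedge dt',
\]
and the first part of the proof applies.
\end{proof}

\section{Extension of divisible Witt forms}

In this section we prove the first part of Theorem \ref{i-ext}. This is the only argument in which the positivity of log discrepancies is used.

\begin{theorem}\label{t-extension}
Let $R$ be a $k$-domain and let $(R,\Delta)$ be klt. A divisible subgroup $N\subseteq\Wo_R$ has no pole over $R$.
\end{theorem}

\begin{proof}
Suppose that there is a pole over $R$. From now on, all poles of $N$ are understood to be over $R$.

\setcounter{step}{0}
\begin{step}
We may assume that $R$ is local, that $k$ is countable, and that $TN=N=\Phi N$.
\end{step}

Localise $R$ at the centre of the pole. Let $N_0\subseteq N$ be a countable divisible subgroup which still has this pole, and replace $N$ by $\sum_{i,j}T^i\Phi^jN_0$. Then $TN=N=\Phi N$ by \eqref{e-basic}.

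The pair, the closed point, the pole, and the elements of $N$ are all defined over a countable perfect subfield of $k$. An extension of perfect ground fields is injective on Witt forms. It changes neither normality, nor discrepancies, nor the regularity of a form along a divisor. So we may replace $k$ by this subfield.

\medskip
Fix $c$ as in Lemma \ref{l-tau}(1) and $0\neq\theta\in\omega_R$. Write $\dv(\theta)+\Delta=a\dv(g)$ with $a\in\Q_{>0}$ and $g\in R$. The log discrepancy of a divisorial valuation with value group $\Z$ is
\[
A(v)=\ord_v(\theta)+1-a\,v(g),
\]
and we extend $A$ homogeneously to multiples of $v$. Since $[c]N\subseteq\WO_R$, Lemma \ref{l-snc} applies to the pullback of $N$ on any regular scheme, generically finite over $R$, on which $\dv(c)$ has simple normal crossing support.

\begin{step}\label{s-finite}
There are finitely many poles $v_1,\dots,v_m$ with the following property. For every pole $v'$ there are $\lambda_i\geq0$ such that
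\begin{equation}\label{e-cones}
A(v')=\sum\lambda_iA(v_i),\qquad v'(f)\geq\sum\lambda_iv_i(f)\quad\text{for all }f\in R,
\end{equation}
with equality for $f=g$.
\end{step}

By \cite[Theorem 4.1]{dJ96}, there is a regular alteration $Y'\to\Spec R$ on which $\dv(c)$ has simple normal crossing support. Let $K'$ be its function field. By \eqref{e-trace} and divisibility, $N=\Tr(f^*N)$. So every pole of $N$ has an extension to $K'$ which is a pole of $f^*N$. By Lemma \ref{l-snc}(2), this extension is monomial on $k(x)$ for one of finitely many transcendence bases $x$ of $K'/k$, one for each stratum of $\dv(c)$.

For a fixed $x$, consider all valuations of $K'$ over $R$, of any rank, which are monomial on $k(x)$. They are Abhyankar. They are the valuations whose rings contain $R$ and all quotients $x^I/Q$, where $Q\in k[x]$ and $x^I$ occurs in $Q$. Hence they form a quasi-compact subset of the Zariski-Riemann space. Restricting to $K$, we find that the poles of $N$ lie in a quasi-compact set of Abhyankar valuations over $R$.

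Therefore finitely many charts $U$ as in Lemma \ref{l-chart}, with $S=\{c,g\}$, contain centres of all the poles. Let $v_1,\dots,v_m$ be those components of their boundary divisors which are poles, listed without repetition. By Lemma \ref{l-snc}(2) and (3), every pole is a monomial valuation on some chart with respect to some of the $v_i$. Its weights are the required numbers $\lambda_i$.

\medskip
Since $(R,\Delta)$ is klt, $A(v_i)>0$ for all $i$. A small increase of $a$ preserves these inequalities, the relations \eqref{e-cones}, and $\Delta\geq0$. We use nothing else about $\Delta$. So we may assume that $(q-1)a\in\Z$ for some $q=p^e>1$.

Let $\psi$ be the Cartier map of $\vartheta=g^{(q-1)a}\theta^{1-q}$. The divisor of $\vartheta$ on $\Spec R$ is $(q-1)\Delta\geq0$, so $\psi(R)\subseteq R$. For every divisorial valuation $v'$ we have
\begin{equation}\label{e-psi}
v'(\psi(f))\geq\tfrac1q\,v'(f)-\bigl(1-\tfrac1q\bigr)A(v').
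\end{equation}

\begin{step}\label{s-graded}
Construction of a graded ring $G$ as in Section \ref{s-extremal}.
\end{step}

Choose $0\neq x\in R$ for which the set of indices minimising $v_i(x)/A(v_i)$ is as small as possible. This set has one element. Otherwise we could take $y\in R$ on which two of the corresponding valuations $v_i/A(v_i)$ differ, and replace $x$ by $x^jy$ with $j\gg0$.

Let $v$ be the minimising valuation, let $\fp\subseteq R$ be its centre, let $t$ be a uniformiser, and set $\kappa=\kappa(v)$. The graded ring of $v$ on $K$ is $\kappa[t,t^{-1}]$. We write $\ini(f)$ for the initial form of $f$. Let $G$ be spanned by the forms $\ini(f)$ of those $0\neq f\in R$ which satisfy
\begin{equation}\label{e-G}
v'(f)\geq\frac{v(f)}{A(v)}\,A(v')\qquad\text{for all poles }v'.
\end{equation}
By \eqref{e-cones}, it suffices to impose this for $v'=v_1,\dots,v_m$. The set $G$ is a graded ring with $G_0=R/\fp$, and each of its nonzero homogeneous elements is $\ini(f)$ for such an $f$. For every $0\neq f\in R$, the element $x^jf$ satisfies \eqref{e-G} when $j\gg0$. Hence $G\cap\Lambda$ generates $\Lambda$.

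Let $y=(y_1,\dots,y_{d-1},t)$, where the $y_i$ lift a separating transcendence basis of $\kappa/k$. Write $\vartheta=u(\dlog y)^{1-q}$, so that $v(u)=-(q-1)A(v)$. Set $\bar\vartheta=\ini(u)(\dlog\ini(y))^{1-q}$, and let $\bar\psi$ be its Cartier map.

If $uf=\sum_{I\in[0,q-1]^d}f_I^qy^I$, then $\psi(f)=f_0$. The initial forms of the $y^I$ are linearly independent over the $q$-th powers, so no cancellation occurs in this sum. It follows that $\bar\psi(\ini f)=\ini(\psi f)$ if equality holds in \eqref{e-psi} for $v$, and $\bar\psi(\ini f)=0$ otherwise. In the first case, \eqref{e-psi} shows that $\psi(f)$ satisfies \eqref{e-G} if $f$ does. Thus $\bar\psi(G)\subseteq G$.

If $\eta\in\omega_K$ has a simple pole along $v$ with residue $\omega$, then
\begin{equation}\label{e-h}
h_\omega=\ini(\vartheta\,\eta^{q-1}),\qquad \deg h_\omega=-(q-1)A(v)<0 .
\end{equation}

\medskip
Set $\bar N=\Res_vN\subseteq\Wo_\kappa$. It is nonzero and $T\bar N=\bar N=\Phi\bar N$. By applying $\Phi$ repeatedly to a nonzero element, we find $0\neq\omega\in\bar N\cap\omega_\kappa$. We fix this $\omega$.

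\begin{step}\label{s-bounded}
If $w$ is a nontrivial real valuation of $\kappa$ over $R/\fp$, then $\m_w\,\omega\subseteq\Omega^{d-1}_{\cO_w}$.
\end{step}

First let $w'$ be a divisorial valuation of $\kappa$ over $R/\fp$. Apply Lemma \ref{l-chart} to the composite of $v$ and $w'$, with $S$ consisting of $c$, $g$, and a lift of a uniformiser of $w'$. We obtain the following.
\begin{enumerate}
\item[$(*)$] There is a two-dimensional regular local ring over $R$, with parameters $s$ and $t'$, such that $v=\ord_{t'}$ and $w'=\ord_{\bar s}$, and such that $\dv(st')$ supports the divisors of $c$, $g$, and $\theta$.
\end{enumerate}
By Lemma \ref{l-snc}(1), $\bar N$ has at most a logarithmic pole along $w'$. In the same way, a chart for $v$ itself shows that $\bar N$ is regular on some model of $\kappa$ of finite type over $R/\fp$.

Now let $B\subseteq\cO_w$ be a normal finitely generated $R/\fp$-algebra with fraction field $\kappa$. By the previous paragraph, $\bar N$ has finitely many poles on $\Spec B$, and they are logarithmic. Together with Lemma \ref{l-tau}(1), this gives $0\neq b\in B$ with $[b]\bar N\subseteq\WO_B\subseteq\WO_{\cO_w}$. For $z\in\m_w$ we have $z^{p^j}\in b\,\cO_w$ when $j\gg0$. Hence
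\[
[z]\bar N=T^j([z]^{p^j}\bar N)\subseteq\WO_{\cO_w},
\]
and $z\omega\in\Omega^{d-1}_{\cO_w}$ by Lemma \ref{l-valring}.

\medskip
By \eqref{e-h} and Lemma \ref{l-ray}, there is $\ell$ which spans an extremal ray of $P^*$ and satisfies $\ell(h_\omega)<0$. By Lemma \ref{l-peak}, $w=\ell|_{\kappa^\times}$ is a real valuation over $R/\fp$.

\begin{step}
The valuation $w$ is divisorial, and $\omega$ has a simple pole along it.
\end{step}

Suppose that $w$ is trivial. Then $\deg$ spans an extremal ray of $P^*$. As $N\subseteq\Wo_R$, the prime $\fp$ has height at least two. Realise $v$ as a prime divisor on a normal model $Y$ which is projective over $R_\fp$, and let $E$ be the normalisation of this divisor. It is a projective variety of positive dimension over the residue field of $\fp$.

Let $\mathcal I$ be the ideal sheaf of the divisor of zeros of $t$ on $Y$, with the component of $v$ removed. If $f\in R$ and $v(f)=j$, then $\mathcal I^j\cdot f/t^j\subseteq\cO_Y$. Hence there is a divisor $H$ on $E$ such that $\dv_E(z)+jH\geq0$ whenever $zt^j\in G$, and therefore also whenever $zt^j\in P$. This effective divisor has degree $j\deg H$ with respect to a fixed polarisation.

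So for a prime divisor $\Gamma\subseteq E$ there is $C>0$ with $|\ord_\Gamma(z)|\leq Cj$ for all $zt^j\in P$. Both $C\deg+\ord_\Gamma$ and $C\deg-\ord_\Gamma$ then lie in $P^*$, which contradicts extremality. Thus $w$ is nontrivial.

By Proposition \ref{p-extremal}, $\omega\notin\Omega^{d-1}_{\cO_w}$. So Step \ref{s-bounded} gives $\Omega^{d-1}_{\cO_w}=\m_w\omega$. By Proposition \ref{p-extremal} again, $(q-1)w(z)\geq-\ell(h_\omega)>0$ for all $z\in\m_w$. Hence $w$ is discrete, and $\Omega^{d-1}_{\cO_w}$ is generated by a single form $dy_1\wedge\dots\wedge dy_{d-1}$ with $y_i\in\cO_w$.

If the centre of $w$ on $k[y_1,\dots,y_{d-1}]$ had height at least two, then after a change of \'etale coordinates we would have $0<w(y_1)\leq w(y_2)$. This is impossible for a generator, since $dy_1\wedge dy_2=y_1\,dy_1\wedge d(y_2/y_1)$. So the centre has height one, and $w$ is divisorial.

\begin{step}
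End of the proof.
\end{step}

Take $s$ and $t'$ as in $(*)$ for $w$. We may assume that $t=t'$. Set $v'=\ord_s$, and define $\ell_0\colon\Lambda\to\Z$ by $\ell_0(zt^j)=\ord_{\bar s}(z)$.

Since $\omega$ has a pole along $w$, the residue of $N$ along $\dv(st)$ is nonzero. By Lemma \ref{l-snc}(3), the monomial valuation $v_\epsilon$ with $v_\epsilon(s)=\epsilon$ and $v_\epsilon(t)=1$ is a pole for every rational $\epsilon>0$. For fixed $0\neq f\in R$ and small $\epsilon$,
\[
v_\epsilon(f)=v(f)+\epsilon\,\ell_0(\ini f),\qquad A(v_\epsilon)=A(v)+\epsilon A(v').
\]
So \eqref{e-G} shows that
\[
\ell_1:=\ell_0-\frac{A(v')}{A(v)}\deg
\]
is nonnegative on $G\cap\Lambda$. As $\ell_1$ is the restriction of a valuation of $\kappa(t)$, it lies in $P^*$.

By \eqref{e-h}, applied to a logarithmic generator $\eta$ on the chart, $h_\omega$ is a unit of $\cO_w$ times $\bar s^{-(q-1)A(v')}t^{-(q-1)A(v)}$. Hence $\ell_1(h_\omega)=0$.

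Both $\ell$ and $\ell_1$ restrict to positive multiples of $\ord_{\bar s}$ on $\kappa^\times$. So $\ell=\alpha\ell_1+\beta\deg$ with $\alpha>0$. Evaluating at $h_\omega$ gives $\beta>0$. This contradicts the extremality of $\ell$.
\end{proof}

\section{Quasi-test submodules of klt singularities}

In this section we deduce the second part of Theorem \ref{i-ext} from the first. Let $X$ be an affine scheme of finite type over a field, let $x\in X$ be a closed point, and let $Z$ be projective over $X$. We write $H^i_x(Z,-)$ for cohomology with support in the fibre over $x$, and set
\[
H^i_x(Z,W\cO)=\varprojlim_nH^i_x(Z,W_n\cO).
\]
The terms of this limit are Artinian modules, so there is no $\varprojlim^1$.

\subsection{Killing $F$-crystals by alterations}

\begin{proposition}\label{p-kill}
Let $X$ be an irreducible affine scheme of finite type and dimension $r$ over a perfect field. Let $x\in X$ be a closed point and let $c\in\cO(X)$ be non-nilpotent. There is a projective alteration $Y\to X_{\mathrm{red}}$, with $Y$ smooth, which has the following property.

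Let $\D\subseteq H^r_x(X,W\cO)$ be a torsion-free subgroup, stable under $F$ and $V$, such that $[c]\D=0$ and $V^i\D\subseteq p\D$ for some $i\geq1$. Then the image of $\D$ in $H^r_x(Y,W\cO)$ is torsion.
\end{proposition}

\begin{proof}
Take a projective alteration $Y_0\to X_{\mathrm{red}}$ with $Y_0$ smooth. As $X$ is affine and $Y_0\to X$ is generically finite, every line bundle on $Y_0$ has a nonzero section. So there is a Cartier divisor $H\geq\dv(c)$ with $-H$ ample. Let $Y\to Y_0$ be a projective alteration, with $Y$ smooth, on which the pullback of $H$ is supported on a simple normal crossing divisor $D$.

\setcounter{step}{0}
\begin{step}\label{k1}
There is an integer $\nu>0$ with the following property for all $n$. If $\bar\alpha\in H^r_x(Y_0,W_n\cO)$ is killed by $[c]$ and lifts to $\alpha\in H^r_x(Y_0,W_n\Omega^\bullet)$, then $\nu\bar\alpha$ maps to zero in $H^r_x(Y,W_n\cO)$.
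\end{step}

The graded pieces of the canonical filtration on $W_n\Omega^a_{Y_0}$ are extensions of $F^j_*\Omega^{a-1}/Z_j\Omega^{a-1}$ by $F^j_*\Omega^a/B_j\Omega^a$ \cite[I, 3.9]{Ill79}. By the Cartier isomorphism, $W_n\Omega^a_{Y_0}$ is therefore a successive extension of modules $F^j_*\mathcal E$, where $\mathcal E$ runs over the finitely many vector bundles $\Omega^b$ and $B_1\Omega^b$. By duality and Serre vanishing, there is $m\geq1$ such that
\begin{equation}\label{e-serre}
H^b_x\bigl(Y_0,W_n\Omega^a\otimes W_n\cO(m'H)\bigr)=0\qquad\text{for all $b<r$, $m'\geq m$, and all $a,n$}.
\end{equation}
The sheaves $\mathcal C_n^a=W_n\Omega^a\otimes W_n\cO((m+a)H)$ form a complex which contains $W_n\Omega^\bullet$. By \eqref{e-serre}, the map $H^r_x(Y_0,\mathcal C_n^\bullet)\to H^r_x(Y_0,W_n\cO(mH))$ is injective. The class $\bar\alpha$ vanishes in its target, because $mH\geq\dv(c)$. So $\alpha$ vanishes in $H^r_x(Y_0,\mathcal C_n^\bullet)$.

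For some $m_1$ independent of $n$, the pullback maps $\mathcal C_n^\bullet$ into the complex
\[
\mathcal L_n^\bullet=W_n\Omega^\bullet_Y(\log D)\otimes W_n\cO_Y(m_1D).
\]
We claim that the cohomology sheaves of $\mathcal L_n^\bullet/W_n\Omega^\bullet_Y(\log D)$ are killed by $m_1!$. The differential is linear for the action of $W_n\cO$ through $F^n$. By \'etale base change, we may therefore assume that $Y$ is an affine space and that $D$ is a union of coordinate hyperplanes.

The complexes are then graded by weights $\mathbf k\in\Z[1/p]^r$, as in the description by integral forms \cite[I.2]{Ill79}. The summand of weight $\mathbf k$ is acyclic if $\mathbf k\notin\Z^r$. Otherwise it is a Koszul complex whose cohomology is killed by every entry of $\mathbf k$. Each weight which occurs in the quotient has an entry in $[-m_1,0)$, and the claim follows.

Hence the pullback of $\alpha$ to $H^r_x(Y,W_n\Omega^\bullet(\log D))$ is killed by $\nu=(m_1!)^{r+1}$. Projecting to $W_n\cO_Y$ proves Step \ref{k1}.

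\begin{step}\label{k2}
For $z\in\D$ and every $n$, the image of $p^{i-1}z$ in $H^r_x(Y_0,W_n\cO)$ lifts to $H^r_x(Y_0,W_n\Omega^\bullet)$.
\end{step}

Set $\mathcal H=H^{r+1}\bigl(R\varprojlim_nR\Gamma_x(Y_0,W_n\Omega^{\geq1})\bigr)$. Let $\partial\colon\D\to\mathcal H$ be the pullback followed by the connecting map. We must show that $\partial(p^{i-1}z)=0$.

The absolute Frobenius acts on $W\Omega^a$ as $p^aF$. So it acts on $\mathcal H$ as $p\phi$, where $\phi$ is induced by the maps $p^{a-1}F$, and $\partial F=p\phi\,\partial$. The endomorphism $\gamma=V^i/p$ of $\D$ satisfies $F^i\gamma=p^{i-1}$. Therefore the elements
\[
y_j=\phi^{ij}\,\partial(p^{i-1}\gamma^jz)
\]
satisfy $y_j=py_{j+1}$ for all $j\geq0$. The group $\mathcal H$ is derived $p$-complete, so $\Hom(\Z[1/p],\mathcal H)=0$. Hence $y_0=0$.

\medskip
By Steps \ref{k1} and \ref{k2}, the image of $\D$ in $H^r_x(Y,W\cO)$ is killed by $\nu p^{i-1}$.
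\end{proof}

\subsection{Change of the ground field}
To treat non-closed points we use Cartier theory \cite[Chapter IV]{Zin84}. By a \emph{Cartier module} over a field $k_0$ we mean a module $M$ over the $p$-typical Cartier ring of $k_0$ on which $V$ is injective and which is $V$-adically complete. An example is $W(B)$ for a $k_0$-algebra $B$.

For a field extension $k_0\subseteq k'$ there is an additive base change functor $M\mapsto M_{k'}$, with a natural map $M\to M_{k'}$ which induces
\[
(M/VM)\otimes_{k_0}k'\simeq M_{k'}/VM_{k'}.
\]
It follows that the functor is exact, that $M\to M_{k'}$ is injective, and that $W(B)_{k'}=W(B\otimes_{k_0}k')$. Moreover, $M_{k'}$ is topologically generated by the subgroups $V^j([a]M)$ with $a\in k'$.

\begin{lemma}\label{l-bc}
Let $X$ be affine of finite type over $k_0$, and let $Z$ be projective over $X$ of dimension $r$. Let $M$ be a Cartier module, and let $\rho\colon H^r_x(Z,W\cO)\to M$ be a $W(k_0)$-linear map which commutes with $F$ and $V$. Then $\rho$ extends to a $W(k')$-linear map $\rho_{k'}\colon H^r_x(Z_{k'},W\cO)\to M_{k'}$ which commutes with $F$ and $V$. If $\rho$ is bijective, then so is $\rho_{k'}$.
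\end{lemma}

\begin{proof}
The groups $H^i_x(Z,W\cO)$ are computed by a bounded \v Cech complex $C^\bullet$ whose terms have the form $W(B)$. The complex $C^\bullet_{k'}$ computes the groups of $Z_{k'}$. Since $C^\bullet$ is exact in degrees greater than $r$, descending induction shows that the module $C^r_0$ of $r$-cocycles commutes with base change.

Now $\rho$ is a map $C^r_0\to M$ which vanishes on the image of $C^{r-1}$, and we let $\rho_{k'}$ be its base change. The last assertion follows from exactness.
\end{proof}

\subsection{The divisible case}

\begin{theorem}\label{t-tau}
Let $R$ be a $k$-domain of klt type. If $\Wo_R$ is divisible, then $\tau_R=\Wo_R$.
\end{theorem}

\begin{proof}
Suppose that $\tau_R\neq\Wo_R$. The map $\Phi$ is surjective on $\Wo_R$ by divisibility, and on $\tau_R$ by Lemma \ref{l-tau}(2). So there is an exact sequence
\begin{equation}\label{e-quot}
0\to\omega_R/\tau^q(\omega_R)\to\Wo_R/\tau_R\xrightarrow{\ \Phi\ }\Wo_R/\tau_R\to0 .
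\end{equation}
Its first term is nonzero, because $\Phi$ is locally nilpotent. After localising at a minimal prime of its support, we may assume that $(R,\m)$ is local and that this term has finite length.

Set $r=\dim R$ and $M=H^r_\m(WR)$, and let $\D\subseteq M$ be the dual of $\Wo_R/\tau_R$. By \eqref{e-dual}, $M$ is torsion-free. By \eqref{e-quot}, $\D/V\D$ is a nonzero submodule of finite length in $M/VM=H^r_\m(R)$. By Lemma \ref{l-tau}(1), $[c]\D=0$ for some $0\neq c\in R$.

Choose a subfield $k_0\subseteq R$, finitely generated over $k$, such that $R/\m$ is finite over $k_0$. Then $R=\cO_{X,x}$ for a closed point $x$ of an affine $k_0$-variety $X$ of dimension $r$, and we may assume that $c\in\cO(X)$. Both $\D$ and $M$ are Cartier modules over $k_0$. Let $k'$ be the perfect closure of $k_0$. By Lemma \ref{l-bc},
\[
\D\subseteq\D_{k'}\subseteq M_{k'}=H^r_x(X_{k'},W\cO).
\]
We have $[c]\D_{k'}=0$, because $[c]V^j=V^j[c]^{p^j}$.

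The module $\D_{k'}$ is finitely generated over the Noetherian twisted power series ring $W(k')[[V]]$. So $\D'=p^j\D_{k'}$ is torsion-free for $j\gg0$. It is nonzero, since it contains $p^j\D$. As $\D'/V\D'$ has finite length, the snake lemma shows that the kernel and the cokernel of $V$ on $\D'/p\D'$ have the same length. Hence $\D'/p\D'$ has rank zero over $k'[[V]]$, and $V^i\D'\subseteq p\D'$ for some $i\geq 1$.

By Proposition \ref{p-kill}, $\D'$ has torsion image in $H^r_x(Y,W\cO)$ for a projective alteration $Y\to(X_{k'})_{\mathrm{red}}$ with $Y$ smooth. Write $Y=Z\otimes_{k_1}k'$, where $k_1\subseteq k'$ is finite over $k_0$, $Z$ is smooth over $k_1$, and $f\colon Z\to X$ is a projective alteration. The scheme $Z_{k'}=Z\otimes_{k_0}k'$ is a nilpotent thickening of $Y$, and the Witt vectors of its nilradical are killed by a power of $p$. So $\D'$ also has torsion image in $H^r_x(Z_{k'},W\cO)$.

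Every prime divisor on $Z\times_X\Spec R$ restricts to a divisorial valuation of $K$ over $R$. By Theorem \ref{t-extension}, the pullback of forms therefore gives maps
\[
W_n\omega_R\to H^0(Z\times_X\Spec R,\,W_n\omega_Z),
\]
which are compatible with $\underline p$, $T$, and $\Phi$. Their duals form a $WR$-linear map $\rho\colon H^r_x(Z,W\cO)\to M$ which commutes with $F$ and $V$. By \eqref{e-trace}, its composition with the pullback $M\to H^r_x(Z,W\cO)$ is multiplication by $\deg f$. By Lemma \ref{l-bc}, we obtain maps
\[
M_{k'}\to H^r_x(Z_{k'},W\cO)\xrightarrow{\ \rho_{k'}\ }M_{k'}.
\]
Their composition is multiplication by $\deg f$, as we see on the topological generators. Hence $\D'$ is torsion, which is a contradiction.
\end{proof}

\section{Characterisation of quasi-$F$-regularity}

It remains to pass from $\omega_R$ to its twists by multiples of $K_R+\Delta$.

\begin{notation}\label{n-pair}
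Let $(R,\m)$ be a normal local $k$-domain of dimension $r$. Fix $0\neq\theta\in\omega_K$ and a $\Q$-divisor $\Delta$ with standard coefficients such that $L=\dv(\theta)+\Delta$ is $\Q$-Cartier. Let $\mathcal D$ be the group generated by $\Delta$ and the Weil divisors.
\end{notation}

\begin{proposition}\label{p-div}
In the setting of Notation \ref{n-pair}, the following are equivalent.
\begin{enumerate}
\item $\theta$ lies in a divisible subgroup of $\Wo_R(-L)$.
\item $\Wo_R(-L)$ is divisible.
\item $\Wo_R(-D)$ is divisible for every $D\in\mathcal D$.
\item $(R,\Delta)$ is quasi-$F$-split, and $\Phi\colon\Wo_R(-p^eL)\to\Wo_R(-p^{e+1}L)$ is surjective for every $e\geq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since the coefficients are standard, $\{D\}\leq\Delta$ for every $D\in\mathcal D$. Hence
\begin{equation}\label{e-standard}
0\neq a\theta\in\omega_R(-D)\quad\Longrightarrow\quad\dv(a)+L\geq D .
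\end{equation}

Assume (1), and let $N(D)$ be the largest divisible subgroup of $\Wo_R(-D)$. We show by induction on $n$ that $W_n\omega_R(-D)\subseteq N(D)$ for all $D\in\mathcal D$. For $n=1$, \eqref{e-standard} gives $a\theta\in[a]N(L)\subseteq N(D)$. If $\xi\in W_{n+1}\omega_R(-D)$, then $\Phi\xi=p\zeta$ for some $\zeta\in N(pD)$. Thus $T\zeta\in N(D)$ and $\xi-T\zeta\in\omega_R(-D)$. This proves (3).

The implication (3) $\Rightarrow$ (4) follows from \eqref{e-basic} and \eqref{e-criteria}, and (2) $\Rightarrow$ (1) is trivial.

Assume (4), and write $\theta=T\sigma$ with $\sigma\in\Wo_R(-pL)$. We show by induction on $n$ that $W_n\omega_R(-D)\subseteq T(\Wo_R(-pD))$ for all $D=p^eL$. For $n=1$, we have $a\theta=T([a]^p\sigma)$, and $[a]^p\sigma\in\Wo_R(-pD)$ by \eqref{e-standard}. If $\xi\in W_{n+1}\omega_R(-D)$, then the induction hypothesis and the surjectivity of $\Phi$ give $\Phi\xi=T\Phi\zeta$ with $\zeta\in\Wo_R(-pD)$. Hence $\xi-T\zeta\in\omega_R(-D)$, which completes the induction. So $p=T\Phi$ is surjective on $\Wo_R(-L)$, which is (2).
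\end{proof}

\begin{theorem}\label{t-main}
In the setting of Notation \ref{n-pair}, the pair $(R,\Delta)$ is quasi-$F$-regular if and only if it is klt and satisfies the conditions of Proposition \ref{p-div}.
\end{theorem}

By duality, conditions (2) and (4) of Proposition \ref{p-div} are the conditions which accompany klt in Theorem \ref{i-main}(2) and (3). So this theorem is Theorem \ref{i-main}.

\begin{proof}
If $(R,\Delta)$ is quasi-$F$-regular, then it is klt by \cite[Theorem 5.9]{KTTWYY}, the version for pairs of their Theorem A. Moreover, $\theta$ lies in the divisible group $\tau_R(L)$, by \eqref{e-criteria} and Lemma \ref{l-tau}(4).

Conversely, assume that $(R,\Delta)$ is klt and satisfies Proposition \ref{p-div}(3). Choose $e$ such that the Cartier index $m$ of $D=p^eL$ is prime to $p$, and write $mD=\dv(g)$. Let $R'$ be the normalisation of $R$ in $K(z)$, where $z^m=g$. This extension is separable of degree $m$, and $D$ pulls back to $\dv(z)$. The $\Z/m$-grading gives
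\begin{equation}\label{e-cover}
W_nR'=\bigoplus_{i=0}^{m-1}[z]^i\,W_nR(iD).
\end{equation}
Dually, $\Wo_{R'}\simeq\bigoplus_i\Wo_R(-iD)$, and this group is divisible.

Define $\Delta'$ by requiring that $K_{R'}+\Delta'$ be the pullback of $L$. Over a prime divisor with coefficient $1-1/n$ in $\Delta$, the ramification index $n'$ is prime to $p$ and divides $n$. The coefficient of $\Delta'$ there is $1-n'/n\geq0$. Logarithmic forms pull back to logarithmic forms, so the log discrepancies of $(R',\Delta')$ are positive as well. Hence $(R',\Delta')$ is klt, and $\tau_{R'}=\Wo_{R'}$ by Theorem \ref{t-tau}.

By \eqref{e-cover}, the inclusion $W_nR(D)\to[z]^{-1}W_nR'$ splits. Lemma \ref{l-tau}(4) now gives
\[
\tau_R(D)=\Tr([z]\Wo_{R'})=\Wo_R(-D).
\]
The map $T^e\colon\Wo_R(-D)\to\Wo_R(-L)$ is surjective, because its target is divisible and $T^e\Phi^e=p^e$. By Lemma \ref{l-tau}(3),
\[
\theta\in\Wo_R(-L)=T^e\tau_R(p^eL)\subseteq\tau_R(L).
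\]
So $(R,\Delta)$ is quasi-$F$-regular by \eqref{e-criteria}.
\end{proof}

\begin{corollary}\label{c-gor}
Let $R$ be a normal $k$-domain, and let $\Delta$ have standard coefficients with $L=K_R+\Delta$ $\Q$-Cartier. Assume that $R(p^eL)$ is Cohen-Macaulay for every $e\geq0$, which is the case if $R$ is Gorenstein and $\Delta=0$. Then $(R,\Delta)$ is quasi-$F$-regular if and only if it is klt and quasi-$F$-split.
\end{corollary}

\begin{proof}
By \eqref{e-criteria} we may assume that $R$ is local, say of dimension $r$. The kernel of
\[
V\colon H^r_\m(W_nR(p^{e+1}L))\to H^r_\m(W_{n+1}R(p^eL))
\]
is a quotient of $H^{r-1}_\m(R(p^eL))=0$. So Theorem \ref{i-main} applies.
\end{proof}

In dimension three the Cohen-Macaulay hypothesis is also necessary.

\begin{corollary}
A three-dimensional normal $\Q$-Gorenstein $k$-domain $R$ is quasi-$F$-regular if and only if it is klt and quasi-$F$-split and $R(p^eK_R)$ is Cohen-Macaulay for every $e\geq0$.
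\end{corollary}

\begin{proof}
If $R$ is quasi-$F$-regular, then $R(D)$ is Cohen-Macaulay for every $\Q$-Cartier Weil divisor $D$ by \cite[Theorem 8.9]{KTTWYY}. The rest is Corollary \ref{c-gor}.
\end{proof}

\end{document}
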